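# Formal models of analytic stacks and Raynaud localization theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which quasi-compact rigid analytic Artin stacks, with quasi-compact separated diagonal, are generic fibers of formal algebraic stacks. The answer is a valuative criterion on the fibers of an atlas. It holds for all Deligne–Mumford stacks and all stacks with affinoid diagonal, over any non-archimedean field and with no tameness assumption. It fails for the classifying stack of a Tate curve. We deduce a Raynaud localization theorem for stacks. We also show that the étale site of a rigid space is recovered from the special fibers of its stacky models.

## 1. Introduction

### 1.1. Background material

Fix a field $k$, complete for a non-trivial valuation of rank 1, with valuation ring $k^\circ$ and pseudo-uniformizer $t$. Much of rigid geometry is deduced from algebraic geometry through the following result.

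**Theorem (Raynaud, [BL1, §4]).** *The generic fiber functor identifies the category of quasi-compact quasi-separated rigid spaces with the localization of the category of quasi-compact admissible formal schemes at the admissible blow-ups.*

António [An] extended this theorem to derived analytic spaces. His proof starts from a classical model of the truncation and climbs the Postnikov tower, so the truncation has to be a space. The moduli problems which motivate the theory, however, give stacks. Analytic stacks are studied in [Yu, PY], and the generic fiber of a formal stack is defined in [Yu]. To our knowledge no general theorem produces a formal stack from an analytic one. The closest results concern smooth rigid groups [BS] and algebraic spaces [Fu].

Applying Raynaud's theorem to a groupoid $R\rightrightarrows U$ does not solve the problem. A blow-up of the model of $U$ which flattens one projection forces a new blow-up of the model of $R$, and the process need not stop. Blow-ups do not even suffice for morphisms. A ramified quadratic extension of $\mathbb Q_p$ gives a point of $B(\mathbb Z/2)$ which extends to no blow-up of $\operatorname{Spf}\mathbb Z_p$.

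### 1.2. Main results

Our *analytic stacks* are quasi-compact Artin stacks whose diagonal is representable by quasi-compact separated morphisms of rigid spaces.

**Theorem 1 (Corollary 6.2.1).** *Every Deligne–Mumford analytic stack has a formal model. So does the quotient of every smooth groupoid in affinoids.*

This follows from a necessary and sufficient condition. Let $Y$ be smooth over an algebraically closed valued field $(C,C^+)$. A *Gauss point* of $Y$ is the point attached to the generic point of the special fiber of a smooth connected formal model of an open subset of $Y$. A *Gauss system* on an atlas $U\to X$ is a non-empty finite set of Gauss points in each geometric fiber, compatible with base change (Definition 3.2.1). No continuity is required.

**Theorem 2 (Theorem 6.1.1).** *For an analytic stack $X$ with atlas $U$, the following are equivalent.*

*(a) $X$ has a formal model.*

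*(b) $U\to X$ carries a Gauss system.*

*(c) Every atlas of $X$ is refined by the generic fiber of an atlas of some formal model of $X$.*

The condition can fail, even when all stabilizers are trivial (Examples 6.2.2 and 6.2.3). Call a morphism of formal stacks a *modification* if its generic fiber is an isomorphism.

**Theorem 3 (Theorem 6.3.1).** *The generic fiber functor identifies the analytic stacks satisfying these conditions with the $\infty$-categorical localization of their formal models at the modifications.*

The next statement is of interest already for rigid spaces. It includes wildly ramified covers.

**Theorem 4 (Corollary 6.3.2).** *If $X$ has a formal model, then the category of étale spaces over $X$ is the filtered colimit of the corresponding categories for the special fibers of its models. The same holds for finite étale covers.*

We work with stacks in groupoids on ordinary rigid spaces, and do not treat derived structures. The models we construct are Artin stacks, even when $X$ is Deligne–Mumford.

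Here is an outline of the proof of (b)⇒(c). A Gauss point spreads out to a smooth formal family only after a ramified extension of the base. An interpolation argument shows that adjoining enough generic points of the fiber has the same effect as this extension (§3). We obtain a birational groupoid. It becomes stable after two blow-ups, and Weil's method turns it into a smooth formal groupoid (§4). This gives models locally for the Nisnevich topology. To glue them, we must extend a non-representable modification from an open substack. We encode the modification by an étale $\mathcal O^+$-lattice and extend the lattice (§5).

Several ideas come from elsewhere. The construction of a group from a birational law is due to Weil and Artin [Ar], and is used for rigid groups in [BS]. Dévissage into smooth maps with connected fibers and étale maps, and the use of minimal subsheaves, follow Rydh [Ry1, Ry2, Ry4]. Proposition 2.2.1 is a variant of flatification for stacks, see [RG, Ry3]. Theorem 4 is an analytic analogue, without tameness, of the étalification theorem of [Ry3]. Gauss points are stably dominated types in the sense of [HL]. Our interpolation lemma is modeled on the fact that a stable type is defined over a long enough sequence of independent realizations.

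### 1.3. Notations and conventions

A *rigid space* is a quasi-compact quasi-separated adic space of finite type over $\operatorname{Spa}(k,k^\circ)$. Open subspaces, open substacks and neighborhoods are taken quasi-compact. The words "by compactness" refer to the constructible topology. For $Z\to X$, we write $Z^{[n]}$ for the $n$-fold fiber product, and $p_0,p_1,\dots$ for its projections. The closed unit disc is $\mathbb B$.

Formal schemes, algebraic spaces and stacks over $k^\circ$ are quasi-compact, quasi-separated and admissible. Their topological spaces are noetherian. They are denoted by Gothic letters, and their generic fibers by the corresponding Latin letters. The *center* of a point is its specialization.

An ideal is *admissible* if it is finitely generated and contains a power of $t$. A *blow-up* is a finite composite of blow-ups of admissible ideals. Blow-ups are pulled back by pulling back the ideals. A morphism lifts to a blow-up of its target in at most one way.

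A *fibration* is a smooth representable morphism with non-empty geometrically connected fibers. An open subset of a fibration is a fibration over its image.

## 2. Review on formal and analytic stacks, and complements

### 2.1. Definitions and quoted results

**Definition 2.1.1.** An *analytic stack* is an étale stack $X$ on rigid spaces whose diagonal is representable and separated, and which has an *atlas*, that is, a smooth surjection $U\to X$ from a rigid space. It is *Deligne–Mumford* if it has an étale atlas. Its set of points is $|X|=|U|/|U^{[2]}|$.

A morphism $E\to X$ of analytic stacks is an *étale space* if its diagonal is an open immersion and, for some atlas $U$ of $X$, the stack $E\times_XU$ is covered by a rigid space étale over $U$.

**Definition 2.1.2.** A *formal stack* is the quotient of a smooth groupoid in formal algebraic spaces. An *atlas* is a smooth surjection from a formal scheme. The generic fiber $\mathfrak X^{\rm rig}$ is the étale stackification of
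$$S\longmapsto \operatorname*{colim}_{\mathfrak S}\mathfrak X(\mathfrak S),$$
where $\mathfrak S$ runs through the formal schemes with generic fiber $S$. A *model* of an analytic stack $X$ is a formal stack with an isomorphism $\mathfrak X^{\rm rig}\simeq X$.

Finite limits of formal stacks are the usual ones modulo $t$-torsion. The generic fiber functor preserves them, and it sends smooth surjections to epimorphisms. Hence $[\mathfrak U/\mathfrak N]^{\rm rig}=[U/N]$.

We use the following results. The first three concern formal schemes.

**(Q1)** Every rigid space has a model. Morphisms and open subsets of generic fibers extend uniquely after a blow-up. Specialization is surjective [BL1].

**(Q2)** If $\mathfrak Y\to\mathfrak S$ has flat generic fiber, then its base change by some blow-up of $\mathfrak S$ is flat, modulo $t$-torsion [BL2].

**(Q3)** Suppose that $\mathfrak Y\to\mathfrak S$ has smooth generic fiber. There is $\mathfrak S'\to\mathfrak S$, étale and surjective on generic fibers, and a finite modification of $\mathfrak Y\times_{\mathfrak S}\mathfrak S'$ which is flat over $\mathfrak S'$ with geometrically reduced fibers [BLR, Theorem 2.1].

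**(Q4)** On a quasi-compact quasi-separated algebraic stack, every quasi-coherent module is the union of its submodules of finite type [Ry2]. Thus, on a formal stack, a finitely generated module between $t^c\mathcal O^n$ and $\mathcal O^n$ extends from any open substack. So do blow-ups.

**(Q5)** For a fibration of affine schemes, the ring of the source is projective over that of the target [RG, I.3.3.1]. If $q:\mathfrak P\to\mathfrak S$ is a fibration and $I$ is an admissible ideal on $\mathfrak P$, there is a smallest ideal $c(I)$ with $I\subset q^*c(I)$. This *content* is admissible, commutes with base change, and is unchanged by restriction to a fiberwise dense open [Ry2, Theorem 6.3 and Lemma 3.8]. If $c(I)$ is invertible, then minimality shows that $I=q^*c(I)$ on a fiberwise dense open.

**(Q6)** A smooth representable morphism factors as a fibration followed by a representable étale morphism [Ro, Theorem 2.5.2]. In particular, the components of the fibers which meet a given section form an open subset.

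### 2.2. Blow-ups

**Proposition 2.2.1.** *Let $q:\mathfrak U\to\mathfrak X$ be smooth and representable, and let $\mathfrak U'\to\mathfrak U$ be a blow-up. There is a blow-up $\mathfrak X'\to\mathfrak X$ such that an open of $\mathfrak U\times_{\mathfrak X}\mathfrak X'$, dense in every fiber over $\mathfrak X'$, lifts to $\mathfrak U'$.*

When $q$ is étale, this open is everything.

*Proof.* By induction it suffices to treat a single ideal $I$. By (Q5) and (Q6) we may assume that $q$ is étale. By noetherian induction, $\mathfrak X$ has a finite filtration by opens such that $q$ is finite over each stratum. Using (Q4), we treat the strata one at a time. So we may assume that $q$ is finite over a closed subset $T$, and that $I$ is invertible away from $T$.

The first Fitting ideal $J$ of $I$ is admissible, and is the unit ideal away from $T$. If $J$ becomes invertible on a blow-up, so does $I$ [RG, I.5.4.3]. Choose an admissible ideal $\mathfrak a$ with zero set $T$ and $q^*\mathfrak a\subset J$. Let $n$ bound the degree of $q$ over $T$.

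Locally near $T$ for the smooth topology, the sheets of $q$ over $T$ extend to sections $\sigma_i$. These are unique up to order modulo $\mathfrak a^n$. The ideal $\prod_i\sigma_i^*J$ contains $\mathfrak a^n$, so it descends to $\mathfrak X$. Blow it up. A factor of an invertible ideal is invertible, so $J$ becomes invertible. ∎

A *formal cover* of a rigid space is the generic fiber of a smooth surjection of formal schemes. Finite open covers are formal covers, and formal covers are stable under base change.

**Corollary 2.2.2.** *Let $\mathfrak U\to\mathfrak X$ be an atlas.*

1. *If $U'\to U$ is a composite of formal covers, then some blow-up of $\mathfrak X$ has an atlas whose generic fiber factors through $U'$.*
2. *Every open of $X$ is the generic fiber of an open in a blow-up of $\mathfrak X$.*

*Proof.* By (Q1) and Proposition 2.2.1, after blowing up $\mathfrak X$ and shrinking the atlas, the atlas maps to any prescribed formal scheme modeling $U$. Pulling back one cover at a time gives (1). For (2), make the preimage of the open formal on an atlas. Its two pullbacks to the groupoid have the same generic fiber, hence coincide. ∎

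### 2.3. Extension of morphisms

**Lemma 2.3.1.** *Let $\mathfrak J$ be a formal algebraic space and $\mathfrak T$ a formal scheme.*

1. *If $J$ has closed diagonal, then $\mathfrak J$ is separated.*
2. *If $\mathfrak J$ is separated, every $T\to J$ extends uniquely to a blow-up of $\mathfrak T$.*
3. *A morphism $\mathfrak J\to\mathfrak T$ with finite generic fiber is proper.*

*Proof.* (1) Take an affine étale chart $\mathfrak U$. The monomorphism $\mathfrak U\times_{\mathfrak J}\mathfrak U\to\mathfrak U\times\mathfrak U$ is generically a closed immersion. By (Q1), a blow-up of the closure of its generic fiber surjects onto its source. So it is proper, hence a closed immersion.

(2) Let $\mathfrak T'\subset\mathfrak T\times\mathfrak J$ be the closure of the graph. By (Q2), applied to an étale chart, we may assume that $\mathfrak T'\to\mathfrak T$ is flat. Its diagonal is then a closed immersion of admissible spaces which is generically an isomorphism, hence an isomorphism. So $\mathfrak T'\to\mathfrak T$ is a flat surjective monomorphism, hence an isomorphism. Uniqueness follows from separatedness.

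(3) We may assume $\mathfrak T$ affine. By (1) and (2), $\mathfrak J$ is separated and is the image of a blow-up of a finite formal $\mathfrak T$-scheme. ∎

By (1), every model of an analytic stack has separated diagonal.

**Proposition 2.3.2.** *By an object over a formal stack $\mathfrak X$ we mean either a morphism to a fixed model $\mathfrak Y$ of an analytic stack, or a representable étale morphism $\mathfrak E\to\mathfrak X$.*

1. *A morphism between the generic fibers of two objects extends uniquely to a blow-up of $\mathfrak X$.*
2. *Let $\mathfrak U\to\mathfrak X$ be an atlas. Suppose that the pullback to $U$ of an object over $X$ extends to a blow-up $\mathfrak U'$ of $\mathfrak U$. Then the object extends to a blow-up of $\mathfrak X$. The two extensions agree on an atlas which maps to $\mathfrak U'$.*

*Proof.* (1) In the first case, apply Lemma 2.3.1(2) to the space of isomorphisms over an affine atlas. Then use Proposition 2.2.1, and descend by uniqueness.

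In the second case, the graph is open in $E\times_XE'$. By Corollary 2.2.2 and the étale case of Proposition 2.2.1, it becomes a formal open after a blow-up of $\mathfrak X$. Its projection to $\mathfrak E$ is étale and representable. The projection and its diagonal are surjective, as they are so generically. Hence it is an isomorphism. A formal open is determined by its generic fiber, which gives uniqueness.

(2) By Proposition 2.2.1 we may assume $\mathfrak U'=\mathfrak U$. Put $\mathfrak N=\mathfrak U\times_{\mathfrak X}\mathfrak U$. Let $\mathfrak N^{\rm reg}$ be the largest open to which the descent datum extends. By (1), and Proposition 2.2.1 for $\mathfrak N\to\mathfrak X$, we may assume it dense in every fiber over $\mathfrak X$.

By uniqueness, the existence of an extension can be checked on a smooth cover. So $\mathfrak N^{\rm reg}$ is stable under inversion and composition. Let $\mathfrak U^\circ$ be its image in $\mathfrak U$. Over a geometric point $x$ of the special fiber of $\mathfrak X$, we get a dense open equivalence relation on $\mathfrak U^\circ_x$. Its classes are open, so by density there is only one. Thus $\mathfrak N^{\rm reg}=\mathfrak U^\circ\times_{\mathfrak X}\mathfrak U^\circ$, and we descend along the atlas $\mathfrak U^\circ$. ∎

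**Definition 2.3.3.** Let $\mathfrak X$ be a model of $X$. A morphism $S\to X$ from a rigid space is *$\mathfrak X$-integral* if it extends to a formal scheme modeling $S$. Two models are *equivalent* if they have the same integral morphisms.

Blow-ups are equivalent to their targets. By Proposition 2.3.2, integrality can be checked on a formal cover of $S$. Two models are therefore equivalent as soon as each has an atlas whose generic fiber is integral for the other.

### 2.4. Gluing

**Lemma 2.4.1.** *Equivalent models $\mathfrak X_1,\mathfrak X_2$ have a common blow-up.*

*Proof.* By Proposition 2.3.2, after blowing up $\mathfrak X_1$ there is a morphism of models $f:\mathfrak X_1\to\mathfrak X_2$. There is also a blow-up $b:\mathfrak X_2'\to\mathfrak X_2$ and a morphism $g:\mathfrak X'_2\to\mathfrak X_1$ with $fg\simeq b$. Replacing $\mathfrak X_2$ by $\mathfrak X_2'$ and $\mathfrak X_1$ by the pullback of $b$, we may assume $fg\simeq\mathrm{id}$.

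There is a blow-up $c:\mathfrak X_1''\to\mathfrak X_1$ with $gfc\simeq c$. Let $\mathfrak X_2''\to\mathfrak X_2$ be its pullback along $g$. Then $f$ and $g$ lift to morphisms between $\mathfrak X_1''$ and $\mathfrak X_2''$. They are mutually inverse by uniqueness of lifts. ∎

**Proposition 2.4.2.** *Let $Y\subset X$ be open. Let $X'\to X$ be an étale space such that every geometric point outside $Y$ has exactly one lift. Put $Y'=Y\times_XX'$. Suppose given a model $\mathfrak Y$ of $Y$, a representable étale $\mathfrak Y'\to\mathfrak Y$ with generic fiber $Y'$, and a model $\mathfrak X'$ of $X'$ containing an open model of $Y'$ equivalent to $\mathfrak Y'$. Then blow-ups of $\mathfrak Y$ and $\mathfrak X'$ form an étale cover of a model of $X$.*

*Proof.* By Lemma 2.4.1 and (Q4), we may assume that the open $\mathfrak X'_Y\subset\mathfrak X'$ is a blow-up of $\mathfrak Y'$. By Proposition 2.2.1, there is a blow-up $b$ of $\mathfrak Y$ whose pullback to $\mathfrak Y'$ factors through $\mathfrak X'_Y$. By the universal property, this is also the pullback of $b$ to $\mathfrak X'_Y$. Extending it to $\mathfrak X'$, we may assume $\mathfrak X'_Y=\mathfrak Y'$.

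Choose atlases $\mathfrak U_1$ of $\mathfrak Y$ and $\mathfrak U_2$ of $\mathfrak X'$. Let $\mathfrak U=\mathfrak U_1\sqcup\mathfrak U_2$, and let $\mathfrak U_Y$ be the open part over $\mathfrak Y$. Glue
$$\mathfrak U_Y\times_{\mathfrak Y}\mathfrak U_Y\qquad\text{and}\qquad \mathfrak U_2\times_{\mathfrak X'}\mathfrak U_2$$
along the part of the second lying over $\mathfrak Y'$. This part is open in the first, because $\mathfrak Y'\to\mathfrak Y$ has open diagonal. Two composable arrows always lie in one of the two pieces, so we obtain a smooth groupoid on $\mathfrak U$. Its generic fiber is $U\times_XU$, by the hypothesis on $X'$. ∎

## 3. Gauss points

A *geometric point* $\bar x$ of $X$ is a point with values in $\operatorname{Spa}(C,C^+)$. Here $C/k$ is complete, algebraically closed and topologically of finite transcendence degree, and $C^+\supset k^\circ$ is an open bounded valuation ring. Its rank is finite. Such points, their isomorphisms and the fibers $Z_{\bar x}$ are computed with any atlas and its groupoid.

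A *morphism* $\bar x'\to\bar x$ is a morphism of these adic spectra over $X$. It is *local* if it preserves the closed point. Two geometric points over the same $x\in|X|$ receive local morphisms from a third. By a point of $Z_{\bar x}$ we mean a point over the closed point.

### 3.1. Patches

**Definition 3.1.1.** Let $Y\to S$ be a smooth morphism of rigid spaces. A *patch* is a fibration of formal schemes $\mathfrak P\to\mathfrak S$, where $\mathfrak S$ models an open of $S$, together with an open immersion $P\subset Y$ over $S$. Patches of a geometric fiber $Y_{\bar s}$ are defined in the same way over $\operatorname{Spf}C^+$.

Let $\operatorname{Spf}B$ be a patch over $C^+$. By (Q5), $B/t$ is free, so $B$ is the completion of a free $C^+$-module. Every non-zero $f\in B[1/t]$ is therefore $af'$, with $a\in C$ and $f'\in B$ non-zero on the special fiber. The formula $|f|=|a|$ defines the *Gauss point* of the patch. It has the same value group as $(C,C^+)$, and it is the only point centered at the generic point of the special fiber.

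The formal opens meeting the special fiber give a basis of neighborhoods of the Gauss point. A function on such an open is regular if it has absolute value at most $1$ at the Gauss point. Hence two patches with the same Gauss point have a common open meeting the special fiber. So base change and products of patches define the base change $\sigma_{\bar s'}$ along any morphism $\bar s'\to\bar s$, and the product $\sigma\otimes\sigma'$, of Gauss points.

**Lemma 3.1.2.** *Let $Y,Y'$ be smooth over $S$.*

1. *Let $\mathfrak P\to\mathfrak S$ be a patch, and $\sigma\in P$ the image of the Gauss point of a geometric fiber. Let $f$ be a morphism from a neighborhood of $\sigma$ to the generic fiber of a formal scheme. After base change by a blow-up of $\mathfrak S$, it extends to a neighborhood of the center of $\sigma$.*
2. *Suppose that an $S$-morphism $f:Y\to Y'$ sends the Gauss point of a patch $\mathfrak P$ at $\bar s$ to that of a patch $\mathfrak P'$. Then it does so at all geometric points of a neighborhood of $s$. Likewise, a relation $f(\sigma)=\sigma'$ between Gauss points of geometric fibers is preserved by every base change.*
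3. *If $Y_{\bar s}$ has pure dimension $d$, a point is a Gauss point if and only if the residue field of its valuation ring has transcendence degree $d$ over that of $C^+$.*
4. *Smooth $S$-morphisms $Y\to Y'$ send Gauss points to Gauss points.*

*Proof.* (1) follows from (Q1) and (Q5).

(2) We may assume that $f$ extends near the generic point of the fiber of $\mathfrak P$ in question. It dominates the corresponding fiber of $\mathfrak P'$. By upper semicontinuity of fiber dimension, it is dominant on nearby fibers. The same argument applies over $\operatorname{Spf}C^+$.

(3) Necessity is clear. Conversely, let $z$ be such a point, with $Y$ affinoid. By density there are $f_0,\dots,f_d\in\mathcal O(Y)\otimes_kC$ such that the $f_i/f_0$ have algebraically independent residues at $z$. Replacing $S$ by $S\times\mathbb B^m$, we may assume $f_i\in\mathcal O(Y)$. Shrink $Y$, choose a model on which the $f_i/f_0$ are regular, and apply (Q3). The center of $z$ is a generic point of the resulting special fiber over $C^+$, so it is a smooth point. Take a section through its component. Then (Q6) gives a patch.

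(4) By Abhyankar's inequality, the residual transcendence degree drops by at most the relative dimension. Apply (3). ∎

### 3.2. Gauss systems

**Definition 3.2.1.** Let $Z\to X$ be smooth, with $Z$ a rigid space. A *partial Gauss system* assigns to each geometric point $\bar x$ a finite set $\Sigma(\bar x)$ of Gauss points of $Z_{\bar x}$, such that
$$\Sigma(\bar x)_{\bar x'}\subset\Sigma(\bar x')$$
for every morphism $\bar x'\to\bar x$, with equality for local morphisms. It is a *Gauss system* if all these sets are non-empty.

In particular $\Sigma(\bar x)$ is stable under the automorphisms of $\bar x$. By Lemma 3.1.2, partial systems can be restricted to opens, multiplied, and pushed forward along smooth $X$-morphisms.

**Lemma 3.2.2.** *If $\mathfrak W$ is an atlas of a model $\mathfrak X$, then $W\to X$ carries a Gauss system.*

*Proof.* Geometric points and their isomorphisms extend to $\operatorname{Spf}C^+$, since they lift to charts. Thus $W_{\bar x}$ has the functorial smooth model $\mathfrak W\times_{\mathfrak X}\operatorname{Spf}C^+$. Each generic point of its special fiber is the center of exactly one point. That point is the image of a Gauss point of an étale chart, so it is a Gauss point. These points form the system. ∎

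A *Gauss germ* at $x\in|X|$ is a smooth $Z\to X$, with $Z$ a rigid space, together with one Gauss point $\zeta(\bar x)\in Z_{\bar x}$ for each $\bar x$ over $x$, compatible with local morphisms. We write $\zeta_n\in Z^{[n]}$ for the image of $\zeta(\bar x)^{\otimes n}$. These points are compatible with all projections and permutations.

**Lemma 3.2.3.** *Suppose that an atlas $U\to X$ carries a Gauss system $\Sigma$. Then at each $x\in|X|$ there is a Gauss germ contained in a partial Gauss system.*

*Proof.* We may assume $U$ affinoid. Let $n$ be the cardinality of $\Sigma(\bar x)$ for $\bar x$ over $x$. Consider pairs consisting of such a point $\bar x$ and an ordering $\sigma_1,\dots,\sigma_n$ of $\Sigma(\bar x)$. Fix one class for the equivalence relation generated by local morphisms, and let $H\subset S_n$ be its stabilizer. For each $\bar x$, the orderings in this class form one $H$-orbit.

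Let $B\subset\mathbb B^n$ be defined by $|u_i-u_j|=1$ for $i\ne j$, and let $\gamma$ be its Gauss point. The points $\sigma_1\otimes\dots\otimes\sigma_n\otimes\gamma$ from our class have a single image in $U^{[n]}\times B$, which is fixed by $H$. This space is separated, so the image has an $H$-stable affinoid neighborhood $Z'$. The action is free, and $Z=Z'/H$ is smooth over $X$. The points in question have a single image in each $Z_{\bar x}$. This germ lies in the pushforward of the product system on $Z'$. ∎

### 3.3. Interpolation

**Proposition 3.3.1.** *Let $Y\to S$ be smooth and let $\sigma$ be a Gauss point of $Y_{\bar s}$. For $N$ large, let $W$ be the $N$-fold product of $Y$ over $S$, and let $\bar w$ be a geometric point above $\sigma^{\otimes N}$. Then $Y\times_SW\to W$ has a patch, over an open neighborhood of $w$, whose Gauss point at $\bar w$ is $\sigma_{\bar w}$.*

*Proof.* We may assume that $S$ is affinoid and that $Y$ is closed in $S\times\mathbb B^r$, with coordinates $y$.

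**Step 1** (Equations for a patch). Take an affine patch through $\sigma$. It contains a rational neighborhood $\{|f_i|\le|g|\ne0\}$ of $\sigma$ in $Y_{\bar s}$, with $f_i,g\in C[y]$ and $|g(\sigma)|=1$. Inverting $g$ gives a patch $\operatorname{Spf}B$ with generic fiber
$$P_0=\{|f_i|\le1,\ |g|=1\}\subset Y_{\bar s}.$$
By density we can enlarge the list of the $f_i$ so that they generate $B$ topologically, together with $g^{\pm1}$.

Let $\mathrm{Pol}$ be the space of polynomials in $y$ of degree at most $D$. Choose $D\ge1$ and $c\ge0$ such that $t^{-c}\mathrm{Pol}(C^+)$ contains $g$ and the $f_i$. Take $N\ge\dim\mathrm{Pol}$.

**Step 2** (The Gauss norm). Let $(C',C'^+)$ be the field of $\bar w$, and let $z_1,\dots,z_N$ be the tautological sections over $W$. We claim that
$$|f(\sigma_{\bar w})|=\max_j|f(z_j(\bar w))|\qquad\text{for } f\in\mathrm{Pol}(C').\tag{3.3.1}$$
By Gaussian elimination, the image of $\mathrm{Pol}(C)$ in $B[1/t]$ has a basis $e_1,\dots,e_m\in B$ with linearly independent reductions. The tuple $(z_j)$ is centered at the generic point of the $N$-th power of the special fiber. So $(e_i(z_j))_{i,j\le m}$ is invertible over $C'^+$. For $f=\sum a_ie_i$, both sides of (3.3.1) equal $\max|a_i|$.

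**Step 3** (Construction of the family). Let $(K,K^+)$ be the completed residue field of $w$. By the theory of elementary divisors, the module
$$L=\{f\in t^{-c}\mathrm{Pol}(K^+): |f(z_j)|\le1\text{ for all }j\}$$
is finitely generated, and its formation commutes with extension to $C'^+$. By (3.3.1), $L\otimes C'^+$ contains $g$ and the $f_i$, and it maps into $B\widehat\otimes C'^+$.

Since $L$ is open, it has generators $\ell_1,\dots,\ell_M$ whose coefficients are functions on an affinoid neighborhood $W_0$ of $w$. Include the coordinates $y$ among them. Shrink $W_0$ so that $|\ell_i(z_1)|\le1$ on it. The $\ell_i$ embed
$$Q=\{|\ell_i|\le1\text{ for all }i\}\subset Y\times_SW_0$$
as a closed subspace of $W_0\times\mathbb B^M$. By (Q1) and (Q2), there is a model $\mathfrak W_0$ such that the closure $\mathfrak Q$ is flat over $\mathfrak W_0$ and $z_1$ extends to a section.

The ring of $\mathfrak Q_{\bar w}$ is $t$-torsion free and topologically generated by $L$. So $g$ is a function on $\mathfrak Q_{\bar w}$. The open where $g$ is invertible has generic fiber $(P_0)_{\bar w}$, and its ring is $B\widehat\otimes C'^+$. This open contains the center of $z_1(\bar w)$. By flatness, $\mathfrak Q\to\mathfrak W_0$ is smooth there. Shrink $\mathfrak W_0$, and take the components of the fibers of the smooth locus which meet $z_1$. ∎

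**Corollary 3.3.2.** *Let $(Z,\zeta)$ be a Gauss germ. For $n$ large, $Z\times_XZ^{[n]}\to Z^{[n]}$ has a patch near $\zeta_n$ whose Gauss point is $\zeta$ at every geometric point above $\zeta_n$.*

*Proof.* Apply the proposition to $Z^{[2]}\to Z$ at a geometric point above $\zeta_1$. The assertion passes from one geometric point above $\zeta_n$ to all of them by local morphisms. ∎

## 4. Local formal models

### 4.1. From a Gauss germ to a formal groupoid

The $n$-th power of the patch of Corollary 3.3.2 shows that the germ $(Z^{[n]},\zeta^{\otimes n})$ satisfies the hypothesis of the next result.

**Proposition 4.1.1.** *Let $(Z,\omega)$ be a Gauss germ. Let $\mathfrak N_0\to\mathfrak W_0$ be a patch of $p_0:Z^{[2]}\to Z$, defined near $\omega_1$, with Gauss point $\omega$ above $\omega_1$. Then there are a formal scheme $\mathfrak W$ modeling an arbitrarily small neighborhood of $\omega_1$, and a smooth groupoid $\mathfrak N\rightrightarrows\mathfrak W$, such that:*

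1. *$N$ is an open subgroupoid of $W^{[2]}$;*
2. *$p_0:\mathfrak N\to\mathfrak W$ is a fibration, and contains as an open a patch $\mathfrak N^\circ\to\mathfrak W$ with the same Gauss points as $\mathfrak N_0$.*

*An arrow of $W^{[2]}$ lies in $N$ whenever the Gauss points of $\mathfrak N_0$ at its two ends agree.*

*Proof.* We write points of $Z^{[2]}$ and $Z^{[3]}$ as $(w_0,w_1)$ and $(w_0,w_1,w_2)$, leaving the isomorphisms in $X$ implicit. For $\mathfrak W_i\to\mathfrak W_0$, put
$$\mathfrak N_i=\mathfrak N_0\times_{\mathfrak W_0}\mathfrak W_i,\qquad \mathfrak D_i=\mathfrak N_i\times_{\mathfrak W_i}\mathfrak N_i .$$
The centers of $\omega_2$ and $\omega_3$ are the generic points of the fibers over the center of $\omega_1$. Call a map *regular* if it extends to a neighborhood of the relevant center. Put
$$\iota(w_0,w_1)=(w_1,w_0),\qquad \delta(w_0,w_1,w_2)=(w_1,w_2).$$

**Step 1** (Two blow-ups suffice). By Lemma 3.1.2(1), there is a blow-up $\mathfrak W_1$ of $\mathfrak W_0$ such that $\iota:\mathfrak N_1\dashrightarrow\mathfrak N_0$ and $\delta:\mathfrak D_1\dashrightarrow\mathfrak N_0$ are regular. As $\mathfrak W_0$ is a formal scheme, it is the blow-up of a single ideal $J$ [BL1]. We write $J(w_i)$ for the pullback of $J$ by $w_i$.

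The map $p_1=p_0\iota$ to $\mathfrak W_0$ is defined on a neighborhood $\mathfrak N_1'$ of the center, with image $\mathfrak W_1'\subset\mathfrak W_1$. Let $K$ be the content of $J(w_1)$, an ideal on $\mathfrak W_1'$. Let $\mathfrak W_2$ be the blow-up of $K$. Near the center of $\mathfrak N_2$ we have
$$J(w_1)=K(w_0).\tag{4.1.1}$$
This ideal is invertible, so $p_1$ extends to a morphism $\mathfrak T\to\mathfrak W_1'$ on a neighborhood $\mathfrak T\subset\mathfrak N_2$ of the center.

Consider the fibration $\mathfrak E=\mathfrak T\times_{p_1,\mathfrak W'_1}\mathfrak N_1'\to\mathfrak T$. It models a neighborhood of $\omega_3$. By base change, the content of $J(w_2)$ is $K(w_1)$.

We compute this content in a second way, near the center of $\mathfrak E$. The pair $(w_1,w_0)$ is regular with values in $\mathfrak N_0$, and $w_1$ is regular with values in $\mathfrak W_1$. So $(w_1,w_0,w_2)$ is regular with values in $\mathfrak D_1$. It preserves the centers, since $\omega_3$ is symmetric. Applying $\delta$, we find that $(w_0,w_2)$ is regular with values in $\mathfrak N_0$, hence in $\mathfrak N_2$. Now (4.1.1) gives $J(w_2)=K(w_0)$.

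Contents are unchanged on fiberwise dense opens. So $K(w_1)=K(w_0)$ near the center of $\mathfrak T$, and $K(w_1)$ is invertible. Therefore $p_1:\mathfrak N_2\dashrightarrow\mathfrak W_2$ is regular. So are $\iota:\mathfrak N_2\dashrightarrow\mathfrak N_2$ and $\delta:\mathfrak D_2\dashrightarrow\mathfrak N_2$.

**Step 2** (Shrinking). The groups $S_2$ and $S_3$ now act on the germs of $\mathfrak N_2$ and $\mathfrak D_2$ at their centers. Choose stable neighborhoods $\mathfrak N^\circ$ and $\mathfrak D\subset\mathfrak N^\circ\times_{\mathfrak W_2}\mathfrak N^\circ$. Replace $\mathfrak N^\circ$ by the image of $\mathfrak D$ under $(w_0,w_1)$. By symmetry, it is stable under $\iota$ and contains all edges of all points of $\mathfrak D$. Let $\mathfrak W$ be its image in $\mathfrak W_2$. Then $\mathfrak D\to\mathfrak N^\circ\to\mathfrak W$ are fibrations.

For $e=(w_0,w_1)\in\mathfrak N^\circ(\mathfrak T)$, with $\mathfrak T$ any formal scheme, the fiber $\mathfrak D_e$ is a fiberwise dense open of $w_0^*\mathfrak N^\circ$. By symmetry it is also one of $w_1^*\mathfrak N^\circ$.

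**Step 3** (The groupoid as a functor). Let $\mathfrak N(\mathfrak T)$ be the set of arrows $g\in W^{[2]}(T)$ with two properties. The ends $w_0,w_1$ extend to $\mathfrak T\to\mathfrak W$. The patches $w_0^*\mathfrak N^\circ$ and $w_1^*\mathfrak N^\circ$ of $T\times_XW$, compared through $g$, have a common fiberwise dense open $\mathfrak P$.

This is a groupoid, and it contains $\mathfrak N^\circ$ by Step 2. It is an étale sheaf, since the largest common open commutes with étale base change. Over the smooth cover $\mathfrak P\to\mathfrak T$, the arrow $g$ is the quotient of two arrows
$$\big((w_2,w_0),(w_2,w_1)\big):\mathfrak P\to\mathfrak N^\circ\times_{\mathfrak W}\mathfrak N^\circ.\tag{4.1.2}$$

We claim that $\mathfrak N^\circ$ is an open subfunctor. Let $\mathfrak T^\circ\subset\mathfrak T$ be the image of the preimage of $\mathfrak D$ under (4.1.2). By smooth descent, $g\in\mathfrak N^\circ(\mathfrak T^\circ)$. Conversely, let $h:\mathfrak T_1\to\mathfrak T$ satisfy $gh\in\mathfrak N^\circ(\mathfrak T_1)$. Then $\mathfrak D_{gh}$ meets $h^*\mathfrak P$ in every fiber, and (4.1.2) maps the intersection into $\mathfrak D$. So $h$ factors through $\mathfrak T^\circ$.

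**Step 4** (Representability). Let $\mathfrak W_a\to\mathfrak W$ be étale, and let $a$ be a section of $\mathfrak N^\circ$ over $\mathfrak W_a$. Let $\mathfrak N_a\subset\mathfrak W_a\times_{\mathfrak W}\mathfrak N$ be the open subfunctor where $\delta(a,g)\in\mathfrak N^\circ$. It is represented by $(p_1a)^*\mathfrak N^\circ$, and $\mathfrak N_a\to\mathfrak N$ is representable and étale.

These maps are jointly surjective. Indeed, given $g$ and a point of $\mathfrak T$, it suffices to choose $a$ passing through $\mathfrak P$ at that point. This is possible because separable points of a fiber of $\mathfrak N^\circ$ are geometrically dense and extend to étale local sections. By (4.1.2) and quasi-compactness of $\mathfrak N^\circ\times_{\mathfrak W}\mathfrak N^\circ$, finitely many $a$ suffice.

Each $\mathfrak N_a\times_{\mathfrak N}\mathfrak N_b$ is open in $\mathfrak N_a\times_{\mathfrak W}\mathfrak W_b$. So these formal schemes form an étale equivalence relation, whose quotient represents $\mathfrak N$. It is smooth over $\mathfrak W$. The fibers of $\mathfrak N_a\to\mathfrak W_a$ are irreducible and meet $\mathfrak N^\circ$, by Step 2. Hence $\mathfrak N$ is a fibration.

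Finally, $N\to W^{[2]}$ is étale, as one sees on the $N_a$. It is a monomorphism by the definition of the functor. So it is an open immersion. If the two Gauss points agree, taking $w_2$ above the common point writes the arrow as a quotient of two arrows of $N^\circ$. ∎

### 4.2. Nisnevich neighborhoods

Call a model $\mathfrak X$ *basic* if it has an atlas $\mathfrak Z\to\mathfrak X$ which is a fibration, such that $\mathfrak Z\times_{\mathfrak X}\mathfrak Z$ contains an open formal scheme $\mathfrak N^\circ$ surjecting onto the first factor. The stack $[\mathfrak W/\mathfrak N]$ above is basic. By Corollary 2.2.2, having a basic model passes to open substacks.

**Proposition 4.2.1.** *Suppose that an atlas $U\to X$ carries a Gauss system. Then there are opens $\emptyset=X_0\subset\dots\subset X_m=X$, and étale spaces $X_j'\to X_j$ with basic models, such that every geometric point of $X_j\setminus X_{j-1}$ has exactly one lift to $X'_j$.*

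*Proof.* Fix $x\in|X|$. Lemma 3.2.3, Corollary 3.3.2 and Proposition 4.1.1 give $\omega$ and $\mathfrak N\rightrightarrows\mathfrak W$, with $\omega$ contained in a partial Gauss system $\Sigma$ on $W$. The morphism $[W/N]\to X$ has open diagonal. Let $X'\subset[W/N]$ be the image of a small neighborhood $W_1$ of $\omega_1$.

**Step 1** ($X'$ is an étale space). Consider the points of $W\times_XU$ which, over some étale $V\to U$, become $N$-equivalent to a section of $W\times_XV\to V$. They form a union $\Omega$ of opens. We claim that $\Omega$ contains every point $(w,u)$ such that $w$ generizes $\omega_1$.

Let $\bar u$ be given by a completed algebraic closure of the residue field of $u$. Take a sufficiently large geometric point $\bar w$ above $(w,u)$ and $\bar u$. The Gauss point of $\mathfrak N^\circ_{\bar w}$ is a base change of $\omega$, so it belongs to $\Sigma(\bar w)$. As $\bar w\to\bar u$ is local, this Gauss point comes from a patch over $\bar u$. Rational points are geometrically dense in the special fiber of that patch. So $N^\circ_{\bar w}$ contains a whole residue class of rational points of $W_{\bar u}$.

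By the implicit function theorem, the rational points of $W_{\bar u}$ which extend to sections over étale neighborhoods of $\bar u$ are dense. One of them lies in this residue class, which proves the claim. By compactness, $\Omega\supset W_1\times_XU$ for $W_1$ small. Finitely many $V$, restricted to the preimage of $X'$, then cover $X'\times_XU$.

**Step 2** (Uniqueness of lifts). We claim that, for $W_1$ small, there is a difference of opens $T\ni x$, contained in the image of $W_1$, such that all arrows of $W_1^{[2]}$ over $T$ lie in $N$.

Otherwise compactness gives an arrow outside $N$ whose ends generize $\omega_1$, and whose image in $|X|$ lies in the same opens as $x$. Let $w$ be one of its ends. Every neighborhood of $w$ meets the fiber over $x$. That fiber is the pro-constructible set $p_1(p_0^{-1}(\omega_1))$. So some generization $w'$ of $w$ lies over $x$.

Let $\bar w'$ be given by a completed algebraic closure of the residue field of $w'$. The point $\omega(\bar w')$ has the same rank as $w'$, and it maps to $\omega_1$. Hence $\operatorname{rk}\omega_1\le\operatorname{rk}w'$. Proper generizations have smaller rank, so $w'=w=\omega_1$. Both ends of the arrow are thus $\omega_1$. The two Gauss points are then $\omega$, so the arrow lies in $N$. This is a contradiction.

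**Step 3** (The filtration). By compactness, finitely many of the sets $T$ cover $|X|$. Take a maximal chain in the finite lattice generated by $\emptyset$, $X$ and the opens defining these sets. Each successive difference lies in one $T$. Restrict the corresponding $X'$. ∎

### 4.3. Gauss sections

**Definition 4.3.1.** Let $F\to X$ be an atlas with a Gauss system $\varphi$ consisting of singletons. A morphism $S\to X$ from a rigid space *realizes* $\varphi$ if $S$ is covered by opens over which $F\times_XS$ has a patch with Gauss point $\varphi$ everywhere. We call $\varphi$ a *Gauss section* if some atlas realizes it.

Products of Gauss sections are Gauss sections. For a basic model, the system of Lemma 3.2.2 is a Gauss section $\zeta$ of $Z\to X$, realized by $Z$.

**Proposition 4.3.2.** *If $\varphi$ is a Gauss section of $F\to X$, then $X$ has a model such that:*

1. *some atlas has a generic fiber which factors through $F$ and realizes $\varphi$;*
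2. *every morphism realizing $\varphi$ is integral.*

*Proof.* Any two models with these properties are equivalent. The properties pass to opens and blow-ups, and can be checked on an open cover. By Proposition 2.4.2, it suffices to construct such a model near each $x\in|X|$.

Apply Corollary 3.3.2 to the germ of $\varphi$ at $x$. The resulting patch has Gauss point $\varphi$ on a whole neighborhood of $\varphi_n$. To see this, pull back to an atlas realizing $\varphi$ and use Lemma 3.1.2(2). Now apply Proposition 4.1.1 inside that neighborhood. All Gauss points of $\mathfrak N^\circ$ equal $\varphi^{\otimes n}$, so $N=W^{[2]}$. Thus $[\mathfrak W/\mathfrak N]$ models an open neighborhood of $x$, and it satisfies (1).

Let $S$ map to this neighborhood and realize $\varphi$. Locally on $S$ there is a patch with Gauss points $\varphi^{\otimes n}$, and these points map to $W$. By Lemma 3.1.2(1), after a blow-up and shrinking, the patch maps to $\mathfrak W$. It gives a formal cover, so $S$ is integral. ∎

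## 5. Lattices

### 5.1. Extension of lattices

A *lattice* on a rigid space $S$ is an $\mathcal O^+$-submodule $\Lambda\subset\mathcal O^n$ on the étale site, locally generated by a basis of $\mathcal O^n$. It is *split* if it has bases on an open cover of $S$. Lattices can be pulled back. The locus where one lattice is contained in another is open.

A module generated by $t^c(\mathcal O^+)^n$ and finitely many global sections is a split lattice: cover $S$ according to which maximal minor is largest. Hence finite sums of lattices are lattices.

**Proposition 5.1.1.** *A lattice $\Lambda$ on an open $S$ of a rigid space $Z$ extends to $Z$.*

*Proof.* Extending over one affinoid at a time, we may assume $Z$ affinoid. Choose $\Lambda_0=t^c(\mathcal O^+)^n\subset\Lambda$. Let $s\in S$, let $\bar s$ be given by a completed algebraic closure of its residue field, and let $\lambda\in\Lambda_{\bar s}$. It suffices to find a lattice on $Z$ which is contained in $\Lambda$ over $S$ and contains $\lambda$ at $\bar s$. By quasi-compactness, a finite sum of such lattices is then an extension.

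Changing $\lambda$ modulo $\Lambda_0$, we may assume that the coordinates of $g\lambda$ are roots of monic polynomials over $\mathcal O(Z)$, for some $g\in\mathcal O(Z)$ with $g(s)\neq0$. Let $Z'\to Z$ be the finite free cover given by their splitting algebras. A product $\Gamma$ of symmetric groups acts on $Z'$, transitively on geometric fibers. There are $\mu\in\mathcal O(Z')^n$ and a lift $\bar s'$ of $\bar s$ with $\mu(\bar s')=g\lambda$.

Choose $a$ with $|t^a|\le|g(s)|$, and let $\rho$ be the rank one lattice $(g,t^a)^{-1}$. Put $S'=S\times_ZZ'$. The locus $O\subset S'$ where $\rho\mu\subset\Lambda$ is a quasi-compact open containing $s'$. Choose a model of $Z'$ and an admissible ideal $\mathfrak a$ on it, which is the unit ideal exactly on a formal open with generic fiber $O$.

We claim that $\mathfrak a^m\rho\mu\subset\Lambda$ over $S'$ for $m$ large. Pass to an étale cover of $S'$ on which $\rho$ and $\Lambda$ are free. Choose a model of this cover, mapping to that of $Z'$, on which $1$ and the coordinates of $\rho\mu$ generate an invertible fractional ideal. Its inverse is an admissible ideal which is trivial over $O$. So it contains a power of $\mathfrak a$, as claimed.

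The lattice
$$L=\Lambda_0+\sum_{\gamma\in\Gamma}\gamma^*(\mathfrak a^m\rho\mu)$$
on $Z'$ is contained in $\Lambda$ over $S'$, and it contains $\lambda$ at $\bar s'$. Its value at a geometric point depends only on the image in $Z$. It remains to descend it.

Let $z\in Z$. Approximating a basis, choose a free lattice on an étale neighborhood $Z_1$ of $\bar z$ with the same value as $L$ at $\bar z$. The two lattices agree on an open of $Z'\times_ZZ_1$ containing the whole fiber. Finite morphisms are closed, so they agree after shrinking $Z_1$. These local lattices glue, since their values agree. ∎

### 5.2. Covers and models described by lattices

Let $V\to S$ be a smooth surjection of rigid spaces. There are a finite affinoid cover $\{S_a\}$ of $S$ and finite étale surjections $V_a\to S_a$, with $\mathcal O(V_a)$ free over $\mathcal O(S_a)$, such that $V_a$ lifts to $V$ on an open cover. Indeed, $V$ has étale local sections, and an étale neighborhood is locally an open in a finite étale cover [Hu, Lemma 2.2.8]. In a Galois closure, the translates of this open cover the fiber. They cover everything after shrinking the base.

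**Lemma 5.2.1.** *There is a lattice on $S$ such that every $T\to S$ which splits it lifts to $V$ after a composite of formal covers.*

*Proof.* Let $\Lambda_a$ be the direct image of $\mathcal O^+_{V_a}$. It is a lattice on $S_a$, generated étale locally by idempotents. If it has a basis over $T\to S_a$, then the structure constants lie in $\mathcal O^+(T)$ and the discriminant is a unit there. So $V_a\times_{S_a}T\to T$ has a finite étale model. Extend each $\Lambda_a$ to $S$ by Proposition 5.1.1, and take the direct sum. ∎

**Proposition 5.2.2.** *Let a formal stack $\mathfrak S$ be a model of a rigid space $S$. There is a lattice $\Lambda$ on $S$ such that a morphism $T\to S$ is $\mathfrak S$-integral if and only if it splits $\Lambda$.*

*Proof.* Take for $V$ the generic fiber of an atlas. Then each $V_a$ is integral, so it extends to a morphism $\mathfrak V_a\to\mathfrak S$ from a formal scheme. After blowing up $\mathfrak S$, each $S_a$ comes from an open $\mathfrak S_a$. By (Q2) on charts and Proposition 2.2.1, we may also assume $\mathfrak V_a\to\mathfrak S_a$ flat. It is then quasi-finite, and it is proper by Lemma 2.3.1(3). So it is finite locally free. Let $\mathcal L_a$ be its algebra.

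The frame bundle $\mathfrak F_a$ of $\mathcal L_a$ is a formal algebraic space. Indeed, an automorphism of a point of $\mathfrak S_a$ which acts trivially on $\mathcal L_a$ lifts flat-locally to an automorphism of a point of the scheme $\mathfrak V_a$, so it is trivial. The generic fiber $F_a$ is open in $S_a\times \mathrm{GL}_n^{\rm an}$. Hence $\mathfrak F_a$ is separated.

Using a basis of $\mathcal O(V_a)$ and rescaling, we have $t^c\mathcal O^n\subset\mathcal L_a\subset\mathcal O^n$. By (Q4), extend $\mathcal L_a$ to a finitely generated module on $\mathfrak S$ satisfying the same inclusions. It generates a lattice $\Lambda_a$ on $S$, because $S$ is étale locally integral. Put $\Lambda=\bigoplus_a\Lambda_a$.

If $T$ is integral, then $\Lambda$ is generated by finitely many sections on an open cover of $T$, so it is split. Conversely, if $T$ splits $\Lambda$, then it locally maps to some $F_a$. By Lemma 2.3.1(2), it is integral. ∎

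### 5.3. Frames

**Lemma 5.3.1.** *Let $\mathfrak X$ be basic, with atlas $\mathfrak Z$ and Gauss section $\zeta$. Let $F\to Z$ be the space of bases of a lattice on $Z$. Then the generic bases above $\zeta$ form a Gauss section $\varphi$ of $F\to X$.*

*Proof.* The space $F$ is a torsor under the generic fiber $G$ of the formal group $\mathrm{GL}_n$. Let $\gamma$ be the Gauss point of $G$. Over a geometric point above $\zeta(\bar x)$, the fiber of $F$ is isomorphic to $G$, and $\gamma$ is invariant under translation. Its image in $F_{\bar x}$ is, by definition, $\varphi(\bar x)$. It is a Gauss point by Lemma 3.1.2(3).

It is the only Gauss point $p$ such that $p$ maps to $\zeta(\bar x)$ and the action sends $p\otimes\gamma$ to $p$. By Lemma 3.1.2(2), these two conditions are preserved by base change. So $\varphi$ is a Gauss system.

At each $x$, Corollary 3.3.2 gives a patch through $\varphi$ over an open of some $F^{[m]}$. That open maps to $Z$, so it realizes $\zeta$. By Lemma 3.1.2(2), the two conditions hold on a neighborhood of $\varphi_m$. Finitely many such neighborhoods form an atlas realizing $\varphi$. ∎

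## 6. Main results

### 6.1. Existence of formal models

**Theorem 6.1.1.** *Let $X$ be an analytic stack and $U\to X$ any atlas. The following are equivalent.*

*(a) $X$ has a model.*

*(b) $U\to X$ carries a Gauss system.*

*(c) For every atlas $V\to X$, some model of $X$ has an atlas whose generic fiber factors through $V$.*

In the situation of (c), we say that the model is *subordinate* to $V$. This property passes to blow-ups. We first record a consequence of (c).

**Lemma 6.1.2.** *Suppose that $Y$ satisfies (c). Let $E\to Y$ be an étale space, and let $V\to Y$ and $V'\to E$ be atlases. There are a model $\mathfrak Y$ subordinate to $V$, and a representable étale $\mathfrak E\to\mathfrak Y$ with generic fiber $E$, subordinate to $V'$.*

*Proof.* Choose an atlas $S\to Y$ and a rigid space $Q$, étale over $S$, which covers $E\times_YS$. Refining $Q$, we may assume that it factors through $V'$. By (Q3) in relative dimension zero, after refining $S$ there is an étale model $\mathfrak Q\to\mathfrak S$.

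The relation $Q\times_{E\times_YS}Q$ is open in $Q\times_SQ$. By Proposition 2.2.1, it is a formal open after a blow-up of $\mathfrak S$. The quotient of $\mathfrak Q$ by this relation is an étale model of $E\times_YS$ over $\mathfrak S$.

Take $\mathfrak Y$ subordinate to $S\times_YV$. By Proposition 2.3.2, the étale model descends to a blow-up of $\mathfrak Y$. A pullback of $\mathfrak Q$ is an atlas of the resulting $\mathfrak E$. ∎

*Proof of Theorem 6.1.1.* We first show that a Gauss system on some atlas implies (c). We argue by induction along the filtration of Proposition 4.2.1. So we may assume the following. An open $Y\subset X$ satisfies (c). An étale space $X'\to X$ has unique lifts outside $Y$. The stack $X'$ has a basic model $\mathfrak X'$, with atlas $\mathfrak Z$. Put $Y'=Y\times_XX'$, and let $V\to X$ be an atlas.

**Step 1** (A lattice for $V$). Apply Lemma 5.2.1 to $V\times_XZ\to Z$, obtaining a lattice $\Lambda_1$ on $Z$. Let $(F_1,\varphi_1)$ be its Gauss section over $X'$, given by Lemma 5.3.1. Choose an atlas $V'\to X'$ which factors through $Z$ and realizes $\varphi_1$.

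**Step 2** (The model over $Y$). Lemma 6.1.2 gives a model $\mathfrak Y$ subordinate to $V|_Y$, and an étale model $\mathfrak Y'\to\mathfrak Y$ of $Y'$ subordinate to $V'|_{Y'}$. An atlas of $\mathfrak Y'$ factors generically through $Z$. By Proposition 2.3.2, a blow-up $\mathfrak Y''$ of $\mathfrak Y'$ therefore maps to $\mathfrak X'$.

**Step 3** (Extension to $X'$). The stack $\mathfrak S=\mathfrak Z\times_{\mathfrak X'}\mathfrak Y''$ is a model of the open $S=Z\times_{X'}Y'$ of $Z$. Take the lattice of Proposition 5.2.2, and extend it to a lattice $\Lambda_2$ on $Z$ by Proposition 5.1.1. Let $(F_2,\varphi_2)$ be its Gauss section. Apply Proposition 4.3.2 to
$$(F_1\times_{X'}F_2,\ \varphi_1\otimes\varphi_2),$$
obtaining a new model $\mathfrak X''$ of $X'$. One of its atlases factors generically through $F_1$, so it splits $\Lambda_1$. By Lemma 5.2.1 and Corollary 2.2.2, after a blow-up $\mathfrak X''$ is subordinate to $V\times_XX'$ and contains an open model $\mathfrak X''_Y$ of $Y'$.

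**Step 4** ($\mathfrak X''_Y$ is equivalent to $\mathfrak Y'$). An atlas of $\mathfrak X''_Y$ factors generically through $F_2$. It thus maps to $S$ and splits $\Lambda_2$. So it is $\mathfrak S$-integral, hence $\mathfrak Y'$-integral.

Conversely, let $\mathfrak T$ be an atlas of $\mathfrak Y''$ such that $T$ factors through $V'$. Then $T$ realizes $\varphi_1$, and there is a morphism $z:T\to Z$ over $X'$. After replacing $\mathfrak T$ by a blow-up, $z$ extends to a morphism over $\mathfrak X'$. The patch $\mathfrak P=z^*\mathfrak N^\circ$ realizes $\zeta$. It is open in $\mathfrak T\times_{\mathfrak X'}\mathfrak Z$, so it maps to $\mathfrak S$. Hence $P$ splits $\Lambda_2$.

By Lemma 3.1.2(1), locally on $T$ and after a blow-up, we can shrink $\mathfrak P$ so that $\Lambda_2$ is free on $P$. Then $\mathfrak P\times\mathrm{GL}_n$ realizes $\varphi_2$. So $T$ realizes $\varphi_1\otimes\varphi_2$, and it is $\mathfrak X''$-integral.

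**Step 5** (Gluing). By Proposition 2.4.2, blow-ups of $\mathfrak Y$ and $\mathfrak X''$ cover a model of $X$. This model is subordinate to $V$, which completes the induction.

We have proved (b)⇒(c). With Lemma 3.2.2, we also have (a)⇒(c). The implication (c)⇒(a) is clear.

It remains to deduce (b) from (c) for the given atlas $U$. By (Q3), there is an atlas $S\to X$ such that $U\times_XS\to S$ has a flat model over some $\mathfrak S$, with geometrically reduced fibers. Its smooth locus $\mathfrak P$ surjects onto $\mathfrak S$. By (c) and Proposition 2.2.1, some model of $X$ has an atlas $\mathfrak W$ mapping to $\mathfrak S$. Then $\mathfrak P\times_{\mathfrak S}\mathfrak W$ is another atlas. Its generic fiber is open in $U\times_XW$, hence smooth over $U$. Push forward the Gauss system of Lemma 3.2.2. ∎

### 6.2. Examples and counterexamples

**Corollary 6.2.1.** *An analytic stack $X$ has a model in each of the following cases.*

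1. *$X$ is Deligne–Mumford.*
2. *$X$ has an affinoid atlas $U$ such that $U\times_XU$ is affinoid.*
3. *$X$ has a morphism, representable by rigid spaces, to a stack with a model.*
4. *$X$ is covered by an étale space which has a model.*

*Proof.* We verify (b). For (1), take all points of the geometric fibers of an étale atlas. For (3), pull back an atlas and its Gauss system. For (4), take the union of the sets $\Sigma$ over the finitely many lifts of a geometric point.

For (2), apply (Q3) to an affine model of $U^{[2]}\to U$. Each $U_{\bar x}$ then has a flat model $\operatorname{Spf}B$ over $C^+$ with geometrically reduced fibers. We claim that $B=\mathcal O^+(U_{\bar x})$. Let $f\in\mathcal O^+(U_{\bar x})$, and choose $n$ with $t^nf\in B$. We have $|f|\le1$ at the Gauss points of all components of all fibers. So $t^nf$ vanishes modulo $t^n$ on a fiberwise dense open. Such an open is schematically dense [EGA, 11.10.10], so $f\in B$.

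Thus $B$ is intrinsic and commutes with base change. The Gauss points of the components of its special fiber form a Gauss system. ∎

Case (2) includes every stack with finite diagonal. Cases (2) and (3) include all quotients of rigid spaces by smooth affinoid groups.

**Example 6.2.2.** Let $E$ be a Tate curve. Then $BE$ has no model. The fiber of $\operatorname{Spa}k\to BE$ at a rank one geometric point is $E_C$. A Gauss system would give a non-empty finite subset of its Berkovich space, stable under $E(C)$. But the retraction onto the skeleton is equivariant, and $E(C)$ acts on this circle with infinite orbits.

**Example 6.2.3.** On $U=\mathbb B^2$, with coordinates $(s,z)$, consider the smooth equivalence relation
$$R=\{(s,z,z'):\ |z-z'|\le|t|\ \text{ or }\ |s|=1\}.$$
The analytic stack $X=U/R$ has trivial stabilizers, and it has no model.

Indeed, choose $(C,C^+)$ and a non-unit $s\in C^+$ which is a unit in the rank one valuation ring $C^\circ$. For $a\in C^+$, let $\bar x_a$ be the image of $(s,a)$. All the $\bar x_a$ have the same rank one generization $\bar x$. A Gauss point of $U_{\bar x_a}$ satisfies $|z-a|\le|t|$, and so does its base change to $\bar x$. Hence $\Sigma(\bar x)$ would meet infinitely many disjoint discs. In particular, the existence of a model is not a condition on stabilizers alone.

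### 6.3. The localization theorem

Let $\mathrm{fSt}$ be the $(2,1)$-category of formal stacks whose generic fiber is an analytic stack. It contains all formal stacks with separated schematic diagonal. Let $\mathrm{AnSt}^{\rm G}$ be the $(2,1)$-category of analytic stacks with an atlas admitting a Gauss system.

**Theorem 6.3.1 (Raynaud localization theorem for stacks).** *Let $\mathcal M$ be the class of modifications. The generic fiber functor induces an equivalence of $\infty$-categories*
$$\mathrm{fSt}[\mathcal M^{-1}]\simeq\mathrm{AnSt}^{\rm G}.$$
*The models of any $X\in\mathrm{AnSt}^{\rm G}$ form a cofiltered category.*

*Proof.* Let $\mathcal C_X$ be the category of pairs $(\mathfrak Y,\ X\to\mathfrak Y^{\rm rig})$. The category $\mathrm{fSt}$ has finite limits, and the generic fiber functor preserves them. So $\mathcal C_X$ has finite limits and is cofiltered.

Every object of $\mathcal C_X$ receives a morphism from a model of $X$. Indeed, pull back an atlas of $\mathfrak Y$ to $X$, choose a subordinate model by Theorem 6.1.1, and apply Proposition 2.3.2. Thus the models form a cofiltered coinitial subcategory.

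We conclude by the criterion of [An, §4.4], whose argument we recall. Let $\Phi$ be a functor on $\mathrm{fSt}$ which inverts $\mathcal M$. Its right Kan extension at $X$ is the limit of $\Phi$ over the models of $X$. This is a diagram of equivalences on a weakly contractible category. So the limit exists, and it equals $\Phi(\mathfrak X)$ for any model $\mathfrak X$. Hence restriction and right Kan extension are inverse equivalences between functors on $\mathrm{AnSt}^{\rm G}$ and functors on $\mathrm{fSt}$ inverting $\mathcal M$. ∎

Write $\text{Ét}(X)$ for the category of étale spaces over $X$. Write $\text{Ét}(\mathfrak X_s)$ for the category of representable étale morphisms of finite presentation to the special fiber $\mathfrak X_s$.

**Corollary 6.3.2.** *Let $X\in\mathrm{AnSt}^{\rm G}$, for example a rigid space. Then*
$$\operatorname*{colim}_{\mathfrak X}\ \text{Ét}(\mathfrak X_s)\ \simeq\ \text{Ét}(X),$$
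*where $\mathfrak X$ runs through the models of $X$. This equivalence identifies the finite étale covers on the two sides.*

*Proof.* Étale morphisms lift uniquely from $\mathfrak X_s$ to $\mathfrak X$. The functor is fully faithful by Proposition 2.3.2(1), and essentially surjective by Lemma 6.1.2. By Lemma 2.3.1(3), an étale model of a finite morphism is proper, hence finite. ∎
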